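\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{que}[theorem]{Question}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Entropy and a conjecture of Furstenberg]{Entropy of locally compact groups and a conjecture of Furstenberg}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the problem of Furstenberg and Ellis for compactly generated, totally disconnected, locally compact groups. To a non-compact locally compact group $G$ we attach an entropy, which in the totally disconnected case is the exponential growth rate of the indices of pointwise stabilizers. For the groups above, we prove that the Samuel compactification $S(G)$ differs from $E(M(G))$, the enveloping semigroup of the universal minimal flow, exactly when this entropy is zero. The same condition decides whether the Bernoulli flow is disjoint from all minimal flows.
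\end{abstract}
\maketitle

\section{Introduction}

This paper asks how much of the dynamics of a locally compact group can be recovered from its minimal flows. For closed vertex-transitive groups of automorphisms of connected, locally finite graphs, and more generally for all compactly generated totally disconnected groups, we show that the answer depends on one numerical invariant of the group.

Groups and spaces are Hausdorff throughout. A \emph{$G$-flow} is a non-empty compact space with a continuous right action of the topological group $G$, and it is \emph{minimal} if all orbits are dense. Every minimal flow is a factor of the \emph{universal minimal flow} $M(G)$ (see \cite{E}). Write $S(G)$ for the Samuel compactification of $G$ in its left uniformity. For each point $x$ of each flow, the orbit map $g\mapsto xg$ extends to a continuous equivariant map $p\mapsto xp$ on $S(G)$. The \emph{enveloping semigroup} $E(X)$ of a flow $X$ is the closure of $G$ in $X^X$. Sending $p$ to the function $x\mapsto xp$ maps $S(G)$ onto $E(M(G))$, and we write $S(G)\cong E(M(G))$ when this map is injective. The question of when this happens is known as Ellis's problem. For $G=\mathbb{Z}$ it goes back to Furstenberg \cite{F}, who expected the map not to be injective. Pestov proposed a general answer.

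\begin{conj}[\cite{P}, p.\ 4163]\label{Pestov}
A topological group $G$ satisfies $S(G)\cong E(M(G))$ only if it is precompact.
\end{conj}

Glasner and Weiss confirmed this for $\mathbb{Z}$ in \cite{GW1} and for many countable groups in \cite{GW2}. Barto\v{s}ov\'a and Zucker \cite{BZ} confirmed it for $S_\infty$ and several other automorphism groups by counting the patterns which occur in minimal flows. The closest predecessor of our work is the theorem of Glasner, Tsankov, Weiss, and Zucker \cite{GTWZ} that the conjecture holds for all discrete groups. They deduce this from \emph{Bernoulli disjointness}, the statement that $2^G$ is disjoint from every minimal flow. Here two flows are \emph{disjoint} if no proper subflow of their product projects onto both. Bernshteyn \cite{Be} gave a short proof of Bernoulli disjointness using the Lov\'asz local lemma.

When $G$ is locally compact, the Bernoulli flow $2^G$ is the space of closed subsets of $G$ with the Fell topology, as in \cite{JZ}. We will determine when the theorem of \cite{GTWZ} extends to totally disconnected groups. Suppose $G$ is locally compact and non-compact, and $V\leq G$ is a compact open subgroup. Then $G$ permutes $G/V$. Write $G_b$ for the stabilizer of a point $b$ and $G_{(B)}$ for the pointwise stabilizer of a finite set $B\subseteq G/V$, and put
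\[
h(G,V)=\liminf_{|B|\to\infty}\ \frac{1}{|B|}\log\max_{b\in B}\,[G_b:G_{(B)}].
\]
A totally disconnected group has \emph{zero entropy} if $h(G,V)=0$ for every $V$. Our main theorem is the following.

\begin{theorem}\label{Main}
Let $G$ be a non-compact, compactly generated, totally disconnected, locally compact group. The following are equivalent.
\begin{enumerate}
\item $S(G)\not\cong E(M(G))$.
\item The Bernoulli flow $2^G$ is disjoint from every minimal $G$-flow.
\item $G$ has zero entropy.
\end{enumerate}
\end{theorem}

Compact generation enters only through a weaker condition, finite prime content (Definition \ref{Primes}). Discrete groups, $p$-adic Lie groups, and profinite-by-discrete groups all satisfy it, and the theorem holds for them as well. Using Haar measure, we define entropy for every non-compact locally compact group, and part of the theorem is true in that generality.

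\begin{theorem}\label{General}
For every non-compact locally compact group, $(3)\Rightarrow(1)\Leftrightarrow(2)$.
\end{theorem}

Both alternatives in Theorem \ref{Main} occur. So Conjecture \ref{Pestov} does not hold as stated, and in this class of groups entropy is the only obstruction to it.

\begin{cor}\label{Examples}\mbox{}
\begin{enumerate}
\item We have $S(G)\not\cong E(M(G))$ for non-compact $p$-adic Lie groups, for Neretin's groups, and for closed, compactly generated linear groups of superlinear growth over local fields.
\item We have $S(G)\cong E(M(G))$ for the automorphism group of a regular tree of finite degree at least $3$.
\item Let an infinite discrete group $\Gamma$ act by automorphisms on a profinite group $K$, and let $G=K\rtimes\Gamma$. Then $S(G)\cong E(M(G))$ iff the action has positive naive entropy.
\end{enumerate}
\end{cor}

The heart of the paper is the implication $(1)\Rightarrow(3)$. Positive entropy says that a positive proportion of any finite configuration can be moved. For dynamical purposes a positive proportion is not enough: minimal $\mathbb{Z}$-flows can have positive entropy, and yet they cannot be independent along syndetic sets (compare \cite{HLY}). We need room to move inside \emph{every} one of a given family of blocks, and we need the moves to be short. Short moves come from a bound on the indices of stabilizers in finite permutation groups. To reach every block, we combine a submodular decomposition with a transversal lemma, which we prove by Haxell's alternating tree method \cite{H}. The implication $(3)\Rightarrow(2)$ adapts Bernshteyn's argument.

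Section 2 defines entropy and collects some facts about permutation groups. Section 3 relates conditions (1) and (2) to the separated covering property of \cite{GTWZ}. Section 4 completes the proof of Theorem \ref{General}, and section 5 that of Theorem \ref{Main}. Section 6 computes examples, proving Corollary \ref{Examples}, and lists the cases which our methods leave open.

\section{Locally compact groups and their entropy}

From now on $G$ is a non-compact locally compact group with a left Haar measure $m$, and $\cN$ is the set of compact neighborhoods of $1_G$. We will often use that the ratio $m(Yg)/m(Y)$ depends only on $g$. Given a non-empty compact $K\subseteq G$, a set $D\subseteq G$ is \emph{$K$-separated} if the sets $dK$ for $d\in D$ are pairwise disjoint.

\begin{defin}\label{Entropy}
For $V\in\cN$ and a finite non-empty $B\subseteq G$, put
\[
V_B=\bigcap_{b\in B}bVb^{-1},\qquad N_V(B)=\max_{b\in B}\frac{m(bVb^{-1})}{m(V_B)},\qquad h(G,V)=\liminf_{|B|\to\infty}\frac{\log N_V(B)}{|B|},
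\]
where the limit is taken over $V$-separated sets. We say that $G$ has \emph{zero entropy} if $h(G,V)=0$ for all $V\in\cN$, and \emph{positive entropy} otherwise.
\end{defin}

\begin{lemma}\label{Thinning}
Let $V\in\cN$.
\begin{enumerate}
\item For each compact $K$, there is a bound on $|D\cap gK|$ valid for all $V$-separated $D$ and all $g\in G$.
\item $h(G,V)=0$ iff for every compact $K$ and $\epsilon>0$ there are arbitrarily large finite $K$-separated sets $B$ with $N_V(B)\leq e^{\epsilon|B|}$.
\item If $V'\in\cN$ is contained in $V$ and $h(G,V')=0$, then $h(G,V)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $dV$ with $d\in D\cap gK$ are disjoint subsets of $gKV$, which proves (1). Applying (1) to $KK^{-1}$ and choosing points greedily, we see that a finite $V$-separated set has a $K$-separated subset containing a fixed proportion of its points. As $N_V(B)$ increases with $B$, this gives (2). Finally, (3) follows from (2) and the inequality $N_V(B)\leq N_{V'}(B)\,m(V)/m(V')$.
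\end{proof}

For the rest of the section, $G$ is totally disconnected. Its compact open subgroups form a base at $1_G$, so only these need to be tested in Definition \ref{Entropy}. If $V$ is such a subgroup, we can regard $V$-separated sets as subsets of $G/V$, and then $N_V(B)=\max_b[G_b:G_{(B)}]$. This recovers the definition given in the introduction.

Call a finite set $A\subseteq G/V$ \emph{rooted at} $o\in A$ if $A$ is $G_o$-invariant and $m(G_a)\leq m(G_o)$ for all $a\in A$. In that case $N_V(A)$ is the order of the permutation group which $G_o$ induces on $A$. Every finite non-empty $B\subseteq G/V$ lies in a rooted set: choose $o\in B$ maximizing $m(G_o)$, and take $A=G_oB$.

\begin{defin}\label{Primes}
$G$ has \emph{finite prime content} if for each compact open subgroup $V$, only finitely many primes divide the orders of the permutation groups induced by $V$ on its finite invariant subsets of $G/V$.
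\end{defin}

\begin{prop}\label{PrimeExamples}
If $G$ is compactly generated, or has an open pro-$p$ subgroup, or has a compact open normal subgroup, then $G$ has finite prime content.
\end{prop}

\begin{proof}
In the first case, $G/V$ carries a connected $G$-invariant graph of some finite degree $d$. List the vertices of a ball around the vertex $V$, starting at the center, so that each later vertex is adjacent to an earlier one. Fixing the vertices one at a time shows that the order of the group induced by $V$ on the ball is a product of integers at most $d$. In the second case, $V$ has a normal pro-$p$ subgroup of finite index. In the third, let $K$ be compact, open, and normal. All orbits of $K$ on $G/V$ have size $[KV:V]$, and $V\cap K$ has finite index in $V$.
\end{proof}

The next lemma is the reason for this definition. It says that a sparse subset of a permutation domain carries little information.

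\begin{lemma}\label{Sparse}
Let $A$ be finite, let $P\leq\sym(A)$, and let $\pi$ be a positive integer divisible by every prime divisor of $|P|$. For all $T\subseteq A$ and all integers $t\geq 0$,
\[
[P:P_{(T)}]\leq\pi^{\,t|T|+2^{-t}|A|}.
\]
In particular, $|P|\leq\pi^{|A|}$.
\end{lemma}

\begin{proof}
Let $Q$ be a Sylow $p$-subgroup of $P$. The Sylow $p$-subgroups of $\sym(A)$ are products of iterated wreath products of cyclic groups of order $p$. Hence $Q$ acts on a forest of complete $p$-ary rooted trees with set of leaves $A$, fixing each root. Consider the internal nodes with a descendant in $T$. At height $j\geq1$ there are at most $\min(|T|,2^{-j}|A|)$ of them, so in total there are at most $u=t|T|+2^{-t}|A|$. Go through these nodes from the roots downwards, and at each one pass to the subgroup fixing its children. Each step has index at most $p$, so $[Q:Q_{(T)}]\leq p^u$. The $p$-part of $[P:P_{(T)}]$ is at most $[Q:Q_{(T)}]$. Now take the product over $p$.
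\end{proof}

\section{The separated covering property}

In this section $G$ need not be totally disconnected. The Fell topology on $2^G$ is generated by the sets $\{Z:Z\cap O\neq\emptyset\}$ for $O$ open and $\{Z:Z\cap K=\emptyset\}$ for $K$ compact, and the action is $Z\cdot g=g^{-1}Z$. The following is the locally compact form of a notion from \cite{GTWZ}.

\begin{defin}
$G$ has the \emph{separated covering property} (SCP) if for every minimal flow $X$, every non-empty open $O\subseteq X$, and every non-empty compact $K\subseteq G$, there is a finite $K$-separated $D\subseteq G$ with $X=\bigcup_{d\in D}Od^{-1}$.
\end{defin}

We may always enlarge $K$, so we assume that $1_G\in K$. For discrete groups, the next theorem is contained in \cite{GTWZ}, where all three conditions are shown to hold.

\begin{theorem}\label{SCP}
The following are equivalent.
\begin{enumerate}
\item $S(G)\not\cong E(M(G))$.
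\item $2^G$ is disjoint from every minimal flow.
\item $G$ has the SCP.
\end{enumerate}
\end{theorem}

We need one lemma for each direction of $(1)\Leftrightarrow(3)$.

\begin{lemma}\label{Amplify}
Suppose $S(G)\not\cong E(M(G))$. Let $X$ be a minimal flow with a continuous pseudometric $\rho$, and fix $\epsilon>0$, a compact $K\subseteq G$, and $n\geq2$. There are disjoint finite sets $A_1,\dots,A_n\subseteq G$ with $K$-separated union such that for every $x\in X$, some $a_i\in A_i$ satisfy $\rho(xa_i,xa_j)<\epsilon$ for all $i,j$.
\end{lemma}

\begin{proof}
First let $n=2$. Take $p\neq q\in S(G)$ which act in the same way on $M(G)$, and hence on every minimal flow. Let $W\supseteq KK^{-1}$ be open, symmetric, and relatively compact. Consider the sets $Z\in2^G$ which meet every $g\overline{W}$ and satisfy $z^{-1}z'\notin W$ for distinct $z,z'\in Z$. They form a closed invariant subset of $2^G$, which is non-empty by Zorn's lemma. Let $D$ be a point in one of its minimal subflows. Then $D$ is $K$-separated and $D\cdot p=D\cdot q\neq\emptyset$. Replacing $p$ and $q$ by $pg$ and $qg$ for some $g\in D\cdot p$, we may assume $1_G\in D\cdot p=D\cdot q$.

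Choose a continuous $f\colon S(G)\to[0,1]$ with $f(p)=0$ and $f(q)=1$. Choose an open $V\ni1_G$ with $|f(gv)-f(g)|<1/4$ and $\rho(xv,x)<\epsilon/4$ for all $g\in G$, $x\in X$, and $v\in V$. Fix $x\in X$. Any $g\in G$ close enough to $p$ has $f(g)<1/4$, $\rho(xg,xp)<\epsilon/4$, and $gV\cap D\neq\emptyset$. So some $a_1\in D$ has $f(a_1)<1/2$ and $\rho(xa_1,xp)<\epsilon/2$. In the same way, some $a_2\in D$ has $f(a_2)>1/2$ and $\rho(xa_2,xq)<\epsilon/2$. Since $xp=xq$, we get $\rho(xa_1,xa_2)<\epsilon$. By compactness of $X$, finitely many pairs $(a_1,a_2)$ suffice. Let $A_1$ and $A_2$ be the sets of their first and second entries.

It remains to pass from $n$ to $2n$. Let $A_1,\dots,A_n$ work for $\epsilon/3$, and let $A$ be their union. Apply the case $n=2$ to $\epsilon/3$, the compact set $AK\cup\{1_G\}$, and the pseudometric $\max_{a\in A}\rho(xa,ya)$, obtaining $B_1$ and $B_2$. The $2n$ sets $B_jA_i$ are disjoint and have $K$-separated union. Given $x$, first choose $b_1,b_2$ for $x$, and then choose the $a_i$ for $xb_1$. The points $xb_ja_i$ are within $\epsilon$ of each other.
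\end{proof}

For the converse, it helps to have a variant of $2^G$ with a dense orbit. Fix a continuous left-invariant pseudometric $\sigma\leq1$ on $G$ for which $\{g:\sigma(1_G,g)<1\}$ lies in a compact set $K_0$. For instance, take $\sigma(g,h)=\sup_k|f(kg)-f(kh)|$, where $f\colon G\to[0,1]$ is continuous with compact support and $f(1_G)=1$. Let $\cB$ be the flow of $1$-Lipschitz functions $(G,\sigma)\to[0,1]$, with the pointwise topology and the action $(z\cdot g)(h)=z(gh)$. Partial $1$-Lipschitz functions extend to all of $G$. So members of $\cB$ can be glued: we may prescribe them independently on any family of sets at mutual distance $1$.

To see that $\cB$ has a dense orbit, let $\kappa$ be the least size of a cover of $G$ by compact sets. Then $\kappa$ is infinite and $(G,\sigma)$ has a dense subset of size at most $\kappa$. So $\cB$ has a base $\{Q_\alpha:\alpha<\kappa\}$ of non-empty sets, with membership in $Q_\alpha$ depending only on the values on a finite set $F_\alpha$. Recursively choose $g_\alpha\notin\bigcup_{\beta<\alpha}g_\beta F_\beta K_0F_\alpha^{-1}$. Gluing gives $z\in\cB$ with $z\cdot g_\alpha\in Q_\alpha$ for every $\alpha$.

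\begin{lemma}\label{Eliminate}
Suppose $G$ has the SCP. Let $X$ be a minimal flow, $Y$ any flow, and $J\subseteq Y\times X\times\cB$ a subflow. If the projection of $J$ to $Y\times\cB$ contains $\{y_0\}\times\cB$ for some $y_0$, then $J$ contains $\{(y,x)\}\times\cB$ for some $(y,x)$.
\end{lemma}

\begin{proof}
Suppose not, and fix $x_0\in X$. For each $y$ there is $z$ with $(y,x_0,z)\notin J$. By compactness, we can find an open cover $P_1,\dots,P_n$ of $Y$, an open $O\ni x_0$, and non-empty open sets $Q_i\subseteq\cB$ so that $J$ misses each $P_i\times O\times Q_i$. We may assume that membership in each $Q_i$ depends only on the values on one finite non-empty set $F$. Let $D$ be an $FK_0$-separated set given by the SCP for $O$. For $d\in D$, pick $i(d)$ with $y_0d\in P_{i(d)}$. Gluing gives $z\in\cB$ with $z\cdot d\in Q_{i(d)}$ for all $d\in D$. Find $x$ with $(y_0,x,z)\in J$, and then $d\in D$ with $xd\in O$. Now $(y_0,x,z)\cdot d$ lies in both $J$ and $P_{i(d)}\times O\times Q_{i(d)}$, which is impossible.
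\end{proof}

\begin{proof}[Proof of Theorem \ref{SCP}]
$(1)\Rightarrow(3)$ Given $X$, $O$, and $K$, write $X=\bigcup_{i\leq n}Ol_i^{-1}$ with $n\geq2$. Choose a continuous pseudometric and $\epsilon>0$ so that each ball of radius $\epsilon$ lies in a member of this cover. Apply Lemma \ref{Amplify} with a compact set containing every $l_iK$, and let $D=\bigcup_iA_il_i$. This set is $K$-separated. For $x\in X$, the points $xa_1,\dots,xa_n$ lie in a common $Ol_j^{-1}$, so $xa_jl_j\in O$.

$(3)\Rightarrow(1)$ Write $M=M(G)$, and suppose $S(G)\cong E(M)$. Since $\cB$ has a dense orbit, there is a factor map $\theta\colon E(M)\to\cB$. The preimages of the constant functions $0$ and $1$ are disjoint compact subsets of $M^M$. So they have disjoint images under the projection $\tau\colon M^M\to M^n$ to some finite set of coordinates. Let $J_n=\{(\tau(p),\theta(p)):p\in E(M)\}$, and let $J_i$ be the projection of $J_n$ to $M^i\times\cB$. Then $J_0=\cB$. By Lemma \ref{Eliminate} and induction, each $J_i$ contains a set of the form $\{y\}\times\cB$. For $i=n$ this contradicts the choice of $\tau$.

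$(3)\Rightarrow(2)$ Let $X$ be minimal, and let $J\subseteq X\times2^G$ be a subflow projecting onto $2^G$. Fix non-empty open sets $O\subseteq X$ and $Q\subseteq2^G$, and fix $Z_0\in Q$. There is a compact $K$ so that $Z\in Q$ whenever $Z\cap K=Z_0\cap K$. Take $D$ as in the SCP, and put $Z=\bigcup_{d\in D}d(Z_0\cap K)$. Then $Z\cdot d\in Q$ for all $d\in D$. Choose $x$ with $(x,Z)\in J$ and $d\in D$ with $xd\in O$. The point $(x,Z)\cdot d$ shows that $J$ meets $O\times Q$. Hence $J=X\times2^G$.

$(2)\Rightarrow(3)$ Suppose the SCP fails for $X$, $O$, and $K$. Choose a non-empty open $O'$ and an open, symmetric, relatively compact $W\ni1_G$ with $O'W^2\subseteq O$. Let $Q\subseteq2^G$ be the non-empty open set of those $Z$ which meet $W$ and miss $KK^{-1}\overline{W}\setminus W$. Put
\[
J=\{(x,Z):(x,Z)\cdot g\notin O'\times Q\text{ for all }g\in G\}.
\]
This is a proper closed invariant subset of $X\times2^G$, and it suffices to show that it projects onto $2^G$. Fix $Z$, let $R=\{g:Z\cdot g\in Q\}$, and let $D$ be a maximal $K$-separated subset of $R$. Any $g\in R$ lies in $dKK^{-1}$ for some $d\in D$. A point of $Z\cap gW$ must then lie in $dW$, so $g\in dW^2$. By compactness and the failure of the SCP, some $x$ has $xd\notin O$ for all $d\in D$. Then $xg\notin O'$ for all $g\in R$, so $(x,Z)\in J$.
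\end{proof}

\section{Ellis's problem for groups of zero entropy}

We use the local lemma in the following form.

\begin{fact}[\cite{AS}, Corollary 5.1.2]\label{LLL}
Consider finitely many events of probability at most $p$, each determined by a finite set of independent coin tosses. Suppose each of these sets meets at most $\Delta$ of the sets, itself included. If $ep\Delta\leq1$, then with positive probability none of the events occurs.
\end{fact}

The next theorem and Theorem \ref{SCP} together prove Theorem \ref{General}. The argument follows \cite{Be}, with entropy controlling the number of dependencies.

\begin{theorem}\label{Zero}
If $G$ has zero entropy, then $G$ has the SCP.
\end{theorem}

\begin{proof}
Fix $X$, $O$, and $K$. Choose a non-empty open $O'$ and a symmetric $V\in\cN$ with $O'V^4\subseteq O$. Put $K_1=KK^{-1}$ and $K_2=V^2K_1$.

We claim that for each $\epsilon>0$ there are arbitrarily large finite $K_2$-separated sets $F$ such that $N_V(F)\leq e^{\epsilon|F|}$ and the open set $O_F=\{x:xF\subseteq O'\}$ is non-empty. Take a finite $L$ with $X=O'L^{-1}$, and put $V'=\bigcap_{l\in L}lVl^{-1}$. By Lemma \ref{Thinning}, there are arbitrarily large $LK_2$-separated sets $B$ with $N_{V'}(B)\leq e^{\epsilon|B|/2}$. Fix $x_0\in X$, choose $l_b\in L$ with $x_0bl_b\in O'$, and let $F=\{bl_b:b\in B\}$. Then $F$ is $K_2$-separated, $|F|=|B|$, and $x_0\in O_F$. Moreover $V_F\supseteq V'_B$, so
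\[
N_V(F)\leq N_{V'}(B)\cdot\max_{l\in L}\frac{m(lVl^{-1})}{m(V')}.
\]
This proves the claim.

Let $\Lambda\subseteq G$ be a maximal $V$-separated set, and for each $g\in G$ pick $\lambda(g)\in\Lambda\cap gV^2$. Mark the points of $\Lambda$ independently, each with probability $1/2$. Call $\lambda\in\Lambda$ \emph{isolated} if it is marked and no other point of $\lambda K_1$ is marked. The isolated points form a $K$-separated set. By Lemma \ref{Thinning}(1), there is $\eta>0$ so that each $\lambda$ is isolated with probability at least $\eta$.

Take a large $F$ as in the claim, with $\epsilon=\eta/2$. Find a finite $E$ with $X=O_FE^{-1}$, and let $E'$ be a maximal $V_F$-separated subset of $E$. For $g\in E'$, consider the event that none of the points $\lambda(gf)$ with $f\in F$ is isolated. Whether $\lambda(gf)$ is isolated depends only on the marks in $gfK_2$, and these sets are disjoint for distinct $f$. So the event has probability at most $e^{-\eta|F|}$, and it depends only on the marks in $gFK_2$.

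Suppose $g'\in E'$ and $g'FK_2$ meets $gFK_2$. Then for some $f,f'\in F$,
\[
g'V_F\subseteq g'f'V(f')^{-1}\subseteq gfK_2K_2^{-1}V(f')^{-1}.
\]
The last set has measure $C\,m(f'V(f')^{-1})$, where $C=m(K_2K_2^{-1}V)/m(V)$. Since the sets $g'V_F$ are disjoint, there are at most $C|F|^2N_V(F)\leq C|F|^2e^{\eta|F|/2}$ such $g'$. For large $F$, Fact \ref{LLL} gives a marking for which none of our events occurs.

Let $D$ consist of the isolated points of the form $\lambda(g'f)$ with $g'\in E'$ and $f\in F$. Given $x\in X$, find $g\in E$ with $xg\in O_F$, then $g'\in E'\cap gV_F^2$, and then $f\in F$ with $d=\lambda(g'f)\in D$. We have $d\in gV_F^2fV^2\subseteq gfV^4$, so $xd\in O'V^4\subseteq O$.
\end{proof}

\section{A closer look at totally disconnected groups}

This section proves the following converse to Theorem \ref{Zero}. Together with Theorem \ref{SCP} and Proposition \ref{PrimeExamples}, it completes the proof of Theorem \ref{Main}, and it shows that Theorem \ref{Main} holds for every non-compact totally disconnected locally compact group with finite prime content.

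\begin{theorem}\label{Positive}
Let $G$ be totally disconnected with finite prime content. If $G$ has positive entropy, then $G$ does not have the SCP.
\end{theorem}

We begin with a combinatorial lemma. It resembles Rado's theorem on independent transversals in matroids, but it assumes nothing about the closure operator beyond monotonicity. The proof is a version of the alternating tree argument of \cite{H}.

\begin{lemma}\label{Transversal}
Let $A$ be a finite set, and let $\cl\colon\mathcal{P}(A)\to\mathcal{P}(A)$ preserve inclusions. Let $B_1,\dots,B_s\subseteq A$ be disjoint. Suppose that $\bigcup_{i\in I}B_i\not\subseteq\cl(T)$ whenever $I\subseteq\{1,\dots,s\}$ and $|T|<2|I|$. Then there is a sequence $a_1,\dots,a_s$, consisting of one point from each $B_i$ in some order, such that $a_i\notin\cl(\{a_1,\dots,a_{i-1}\})$ for all $i$.
\end{lemma}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. Refer to the $B_i$ as blocks. Consider lists $x_1,Y_1,\dots,x_k,Y_k$, where each $x_j$ is a point and each $Y_j$ is a possibly empty sequence of points. Put $T_j=\{x_1,\dots,x_{j-1}\}\cup Y_1\cup\dots\cup Y_{j-1}$. Call the list a \emph{state} if the following hold.
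\begin{enumerate}
\item[(a)] The concatenation $Y_1\cdots Y_k$ consists of one point from each of $B_2,\dots,B_s$.
\item[(b)] Each $x_j$ lies outside $\cl(T_j)$, and it lies in $B_1$ or in a block meeting $Y_1\cup\dots\cup Y_{j-1}$.
\item[(c)] No $y\in Y_j$ lies in $\cl(T_j\cup T')$, where $T'$ is the set of predecessors of $y$ in $Y_j$.
\end{enumerate}
The induction hypothesis provides a state with $k=1$.

Suppose we are given $x_1,Y_1,\dots,x_i,Y_i$, where the points of $Y_1\cdots Y_i$ come from distinct blocks other than $B_1$ and at most one $Y_j$ is empty. Then some $x_{i+1}$ satisfies (b). Indeed, the total length $u$ of the $Y_j$ is at least $i-1$, there are $u+1$ blocks to choose from, and $|T_{i+1}|\leq i+u<2(u+1)$.

In particular, a state with no empty $Y_j$ can be extended by a point and an empty sequence. So we may define the \emph{signature} of a state to be $(|Y_1|,\dots,|Y_j|)$, where $j$ is least with $Y_j$ empty, after extending if necessary. There are finitely many signatures. Take a state whose signature is lexicographically least, and let $j$ be as just described. No term of the sequence
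\[
Y_1\cdots Y_{j-1}\,x_j\,Y_{j+1}\cdots Y_k
\]
lies in the closure of its predecessors. If $x_j\in B_1$, we are done.

Otherwise $x_j$ lies in the same block as some $y\in Y_i$ with $i<j$. Let $Y_i'$ be $Y_i$ with $y$ deleted, and let $Y'=Y_{i+1}\cdots Y_{j-1}\,x_j\,Y_{j+1}\cdots Y_k$. As observed above, we can choose $x'$ so that the list
\[
x_1,Y_1,\dots,x_{i-1},Y_{i-1},x_i,Y_i',x',Y'
\]
satisfies (b). It satisfies (a), and it satisfies (c) because $\cl$ preserves inclusions. Its signature is smaller than that of the original state, a contradiction.
\end{proof}

Now fix $G$ as in Theorem \ref{Positive}. Choose a compact open subgroup $V$ with $h(G,V)>0$, and write $\Omega=G/V$. There are $c>0$ and $n_0$ with
\begin{equation}\label{Hall}
N_V(B)\geq e^{c|B|}\quad\text{for all finite }B\subseteq\Omega\text{ with }|B|\geq n_0.
\end{equation}
Let $\pi$ be the product of the primes given by Definition \ref{Primes}. These primes serve for every point stabilizer, as all point stabilizers are conjugate to $V$.

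Since $\Omega$ is infinite and $V$ has finite orbits, $\Omega$ carries $G$-invariant graphs of arbitrarily large finite degree. Fix such a graph, of degree $r-1$, and an integer $t$ so that
\begin{equation}\label{Degree}
(t/r+2^{-t})\log\pi\leq c/4.
\end{equation}
The graph need not be connected. Write $\dist$ for the graph distance, and write $T^+$ for the set of points at distance at most $1$ from $T$. Each $\{a\}^+$ has $r$ points, and a ball of radius $j$ has at most $r^j$ points.

\begin{defin}
A point $a\in\Omega$ is \emph{free over} $T\subseteq\Omega$ if there are $h\in G$ and $a'\in\{a\}^+$ such that $h$ fixes $T^+$ pointwise and $0<\dist(ha',a')\leq12$.
\end{defin}

A point which is free over $T$ is free over every subset of $T$. We would like to say that only $O(|T|)$ points fail to be free over $T$. This is false in general: in a tree, fixing two vertices fixes the whole path between them. The next lemma shows that it becomes true one layer at a time. The set $A'$ comes from the principal partition of a submodular function (see \cite{Fu}). The point is that $A'$ is canonical, hence invariant, so the lemma can be applied to it again.

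\begin{lemma}\label{Layer}
There are constants $n_1$ and $C$ with the following property. Let $U=G_o$ for some $o\in\Omega$. Let $A\subseteq\Omega$ be finite and $U$-invariant, with $|A|\geq n_1$ and $m(G_a)\leq m(U)$ for all $a\in A$. Then there is a $U$-invariant $A'\subsetneq A$ such that for every $T\subseteq A\setminus A'$, at most $C|T|$ points of $A\setminus A'$ fail to be free over $A'\cup T$.
\end{lemma}

\begin{proof}
Let $n_1=\max(n_0,1,4c^{-1}\log r)$. Let $P$ be the permutation group induced by $U$ on $A^+$, and let $\cH\subseteq P$ consist of the permutations which move no point by a distance greater than $6$. We first show that $\cH$ is large.

If $a$ and $b$ are adjacent, then $[G_b:G_a\cap G_b]\leq r$, so $m(G_b)\leq r\,m(G_a)$. Hence $m(G_b)\leq r\,m(U)$ for all $b\in A^+$. By \eqref{Hall},
\[
|P|=\frac{m(U)}{m(U\cap G_{(A^+)})}\geq\frac{N_V(A^+)}{r}\geq\frac{e^{c|A^+|}}{r}.
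\]
Let $T_0\subseteq A$ be maximal such that the sets $\{a\}^+$ for $a\in T_0$ are disjoint. Then $|T_0|\leq|A^+|/r$, so Lemma \ref{Sparse} and \eqref{Degree} give $[P:P_{(T_0)}]\leq e^{c|A^+|/4}$. Every point of $A^+$ is within distance $3$ of $T_0$, so $P_{(T_0)}\subseteq\cH$. It follows that
\[
\log|\cH|\geq\tfrac34c|A^+|-\log r\geq\tfrac12c|A|.
\]

Let $\xi$ be a uniformly random member of $\cH$. For $J\subseteq A$, let $H(J)$ be the Shannon entropy of the restriction of $\xi$ to $J^+$. The function $H$ is increasing and submodular, with $H(\emptyset)=0$ and $H(A)=\log|\cH|$. We have $H(\{a\})\leq\beta:=6r\log r$, since each of the $r$ points of $\{a\}^+$ has at most $r^6$ possible images. Also, $\cH$ is invariant under conjugation by $P$, so $H(uJ)=H(J)$ for $u\in U$.

Put $\gamma=c/4$. By submodularity, the subsets $J\subseteq A$ which minimize $H(J)-\gamma|J|$ are closed under unions. Let $A'$ be the largest of them. Then $A'$ is $U$-invariant, and $A'\neq A$ because $H(A)-\gamma|A|>0$.

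Fix $T\subseteq A\setminus A'$, and let $J$ be the set of points of $A\setminus A'$ which are not free over $A'\cup T$. Suppose $u,u'\in U$ induce members of $\cH$ which agree on $(A'\cup T)^+$. Then $u^{-1}u'$ fixes $(A'\cup T)^+$ pointwise, and it moves each $b\in A^+$ by $\dist(u'b,ub)\leq12$. By the definition of $J$, it fixes $J^+$ pointwise. So the restriction of $\xi$ to $J^+$ is determined by its restriction to $(A'\cup T)^+$. Using the choice of $A'$, we get
\[
\gamma|J|\leq H(A'\cup J)-H(A')\leq H(A'\cup T)-H(A')\leq\beta|T|.
\]
Thus $C=\beta/\gamma$ works.
\end{proof}

\begin{prop}\label{FreeTransversal}
There is $\ell$ with the following property. Whenever $B_1,\dots,B_s\subseteq\Omega$ are disjoint sets of size $\ell$, there is a sequence $a_1,\dots,a_s$, consisting of one point from each $B_i$ in some order, such that each $a_i$ is free over $\{a_1,\dots,a_{i-1}\}$.
\end{prop}

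\begin{proof}
Take an integer $\ell\geq n_1+2C$. Let $A_0\supseteq\bigcup_iB_i$ be rooted at some $o$. Applying Lemma \ref{Layer} repeatedly with $U=G_o$, we obtain $U$-invariant sets $A_0\supsetneq A_1\supsetneq\dots\supsetneq A_k$ with $A_{j+1}=A_j'$ and $|A_k|<n_1$. Put $L_j=A_j\setminus A_{j+1}$. For $T\subseteq A_0$, define
\[
\cl(T)=A_k\cup\bigcup_{j<k}\{a\in L_j:a\text{ is not free over }A_{j+1}\cup(T\cap L_j)\}.
\]
This operator preserves inclusions, and $|\cl(T)|<n_1+C|T|$. If $|T|<2|I|$, then $|\cl(T)|<\ell|I|$. So Lemma \ref{Transversal} gives a sequence with one point in each $B_i$, no term of which lies in the closure of its predecessors. In particular, no term lies in $A_k$.

Rearrange this sequence so that the terms in $L_{k-1}$ come first, then those in $L_{k-2}$, and so on, keeping the order within each layer. Consider a term $a\in L_j$, and let $T$ be the set of its old predecessors. Its new predecessors lie in $A_{j+1}\cup(T\cap L_j)$, and $a$ is free over this set because $a\notin\cl(T)$.
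\end{proof}

\begin{proof}[Proof of Theorem \ref{Positive}]
Consider the colorings $x\colon\Omega\to\{1,\dots,r^{12}\}$ with $x(a)\neq x(b)$ whenever $0<\dist(a,b)\leq12$. Such colorings exist by a greedy construction, and they form a flow under the action $(x\cdot g)(a)=x(ga)$. Let $X$ be a minimal subflow. Fix $x_0\in X$ and a set $B\subseteq\Omega$ of size $\ell$, and put
\[
O=\{x\in X:x\text{ agrees with }x_0\text{ on }B^+\},\qquad K=\{g\in G:gV\in B\}.
\]
Let $D$ be any finite $K$-separated set. We will find $x\in X$ with $xd\notin O$ for all $d\in D$.

The sets $dB$ for $d\in D$ are disjoint. By Proposition \ref{FreeTransversal}, we can list $D$ as $d_1,\dots,d_s$ and choose $a_i\in d_iB$ free over $\{a_1,\dots,a_{i-1}\}$. Let $h_i\in G$ and $a_i'\in\{a_i\}^+$ witness this. Note that $d_i^{-1}a_i'\in B^+$.

Define $x_1,\dots,x_s\in X$ recursively. Since $0<\dist(h_ia_i',a_i')\leq12$, the colorings $x_{i-1}$ and $x_{i-1}\cdot h_i$ differ at $a_i'$. Let $x_i$ be one of these two whose value at $a_i'$ is not $x_0(d_i^{-1}a_i')$. For $j>i$ the element $h_j$ fixes $a_i'$, so $x_s(a_i')=x_i(a_i')$. Therefore $x_s\cdot d_i$ and $x_0$ differ at $d_i^{-1}a_i'$, and $x_s\cdot d_i\notin O$ for every $i$.
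\end{proof}

\section{Some examples}

We finish by deciding which of several familiar groups have zero entropy. By Theorems \ref{General} and \ref{Positive}, the three propositions below prove Corollary \ref{Examples}.

\begin{prop}\label{ZeroExamples}
A non-compact locally compact group $G$ has zero entropy in each of the following cases.
\begin{enumerate}
\item $G$ has a base of conjugation-invariant neighborhoods of $1_G$.
\item $G$ is a $p$-adic Lie group.
\item $G$ is totally disconnected, has finite prime content, and has an open subgroup $H_1\times H_2$ with both factors non-compact.
\item $G$ is a closed subgroup of $\mathrm{GL}_n(k)$ for a local field $k$, and $G$ is generated by a symmetric $Q\in\cN$ with $m(Q^j)/j$ unbounded.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{Thinning}(3), it is enough to let $V$ run over a base at $1_G$.

(1) If $V$ is invariant, then $N_V(B)=1$ for all $B$.

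(2) The uniform pro-$p$ open subgroups form a base, and each is a product of $d=\dim G$ procyclic subgroups (see \cite{DDMS}, Chapters 3, 4, and 8). A permutation of $A$ of $p$-power order has order at most $|A|$. So for such a subgroup $V$ and any rooted $A\subseteq G/V$, we have $N_V(A)\leq|A|^d$.

(3) Let $V=V_1\times V_2$ with $V_i\leq H_i$ compact and open, and take large rooted sets $A_i\subseteq H_i/V_i$. Then $A=A_1\times A_2$ is rooted, and the group induced on $A$ by the stabilizer of the root is the product of the groups induced on $A_1$ and $A_2$. Lemma \ref{Sparse} gives $N_V(A)\leq\pi^{|A_1|+|A_2|}$, with $\pi$ depending only on $V$, while $|A|=|A_1||A_2|$.

(4) Fix an operator norm, a bound $R\geq1$ for it on $Q$, and put $G(\delta)=\{g\in G:\|g-1\|\leq\delta\}$. For small $\delta$, the set $Q$ is a union of at most $\delta^{-D}$ subsets of diameter at most $\delta/R$, where $D$ is a constant. Each of these lies in a left translate of $G(\delta)$, so $m(G(\delta))\geq\delta^Dm(Q)$. Given $V$, choose a small $\delta$ with $G(\delta)\subseteq V$. If $B\subseteq Q^j$, then $V_B\supseteq G(\delta R^{-2j})$. The modular function is at most exponential in $j$ on $Q^j$, so $\log N_V(B)=O(j)$. On the other hand, a maximal $V$-separated subset of $Q^j$ has at least $m(Q^j)/m(VV^{-1})$ points.
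\end{proof}

Case (1) includes the discrete groups treated in \cite{GTWZ}. Case (3) includes Neretin's groups. These are compactly generated (see \cite{CD}), and the stabilizer of a partition of the boundary into two non-empty clopen sets has an open subgroup of the required form.

\begin{prop}
Let $\mathcal{T}$ be an infinite, locally finite tree without leaves, and let $G\leq\aut(\mathcal{T})$ be closed with finitely many orbits of vertices. If the pointwise stabilizer of every half-tree is non-trivial, then $G$ has positive entropy. Hence $S(G)\cong E(M(G))$.
\end{prop}

\begin{proof}
There are finitely many orbits of directed edges. So there is $j$ such that for each edge $vw$, some element of $G$ fixes the half-tree on the side of $v$ and moves a vertex within distance $j$ of $v$. Let $V$ be the pointwise stabilizer of the ball of radius $j$ around a vertex $o$, and let $K=\{g:\dist(go,o)\leq j\}$.

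If $B$ is finite and $K$-separated, then the vertices $bo$ for $b\in B$ are at mutual distance greater than $j$. List them as $v_1,\dots,v_s$ in order of non-decreasing distance from $v_1$. For $i>1$, choose an edge at $v_i$ leading away from $v_1$. The half-tree on the side of $v_i$ contains the balls of radius $j$ around $v_1,\dots,v_{i-1}$. So some element fixes these balls pointwise but does not fix the ball around $v_i$ pointwise. This gives $N_V(B)\geq2^{s-1}$, and $h(G,V)>0$ by Lemma \ref{Thinning}(2). Since $G$ acts properly and cocompactly on $\mathcal{T}$, it is compactly generated, and Theorem \ref{Main} applies.
\end{proof}

For an action of $\Gamma$ by automorphisms on a profinite group $K$, the \emph{naive entropy} is
\[
\sup_V\ \inf_F\ \frac{1}{|F|}\log\Big[K:\bigcap_{\gamma\in F}\gamma(V)\Big],
\]
where $V$ ranges over the open normal subgroups of $K$ and $F$ over the finite non-empty subsets of $\Gamma$. For amenable $\Gamma$ this is the usual topological entropy (see \cite{LR}).

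\begin{prop}
Let $\Gamma$ be infinite. Then $G=K\rtimes\Gamma$ has zero entropy iff the action of $\Gamma$ on $K$ has zero naive entropy.
\end{prop}

\begin{proof}
Let $V\neq K$ be open and normal in $K$. If $B$ is finite and $V$-separated with image $F\subseteq\Gamma$, then $|F|\leq|B|\leq[K:V]\,|F|$ and $N_V(B)=[K:\bigcap_{\gamma\in F}\gamma(V)]/[K:V]$. The index $[K:\bigcap_{\gamma\in F}\gamma(V)]$ is at least $2$, so the infimum over $F$ can only approach $0$ along large sets. Hence $h(G,V)=0$ iff this infimum is $0$. For $V=K$ both quantities vanish.
\end{proof}

The group $K\rtimes\Gamma$ has finite prime content by Proposition \ref{PrimeExamples}, so Corollary \ref{Examples}(3) follows. For example, $K\rtimes\mathbb{Z}$ satisfies Conjecture \ref{Pestov} exactly when the defining automorphism of $K$ has zero topological entropy.

Theorem \ref{Positive} uses its hypotheses in two places, and we have not been able to remove either. First, the elements $h_j$ fix the earlier points exactly. In the presence of a connected component they would only move them slightly, and these errors could accumulate.

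\begin{que}
Does Theorem \ref{Main} hold for all non-compact, compactly generated, locally compact groups?
\end{que}

Second, Lemma \ref{Sparse} gives no uniform bound for large symmetric groups. Without finite prime content, positive entropy might come entirely from elements which move points far away.

\begin{que}
Is there a numerical invariant which decides Ellis's problem for totally disconnected locally compact groups without finite prime content?
\end{que}

\end{document}
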